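\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate,hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{theoremi}{Theorem}
\newtheorem{corollaryi}[theoremi]{Corollary}
\newtheorem*{problem*}{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{The uniform structure of $\ell_p\oplus\ell_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for $1<p<\infty$ and $p\neq 2$, the space $\ell_p\oplus\ell_2$ is not determined by its uniform structure: it is uniformly homeomorphic to continuum many mutually nonisomorphic Banach spaces. This answers a question left open by the work of Johnson, Lindenstrauss and Schechtman and of Kalton and Randrianarivony, and it completes the list of finite sums of reflexive $\ell_p$ spaces with a unique uniform structure. The homeomorphisms are assembled from maps which are linear up to an error that is small compared with the norm. The main step is a construction of Hilbertian quotients of $L_p$ which have sections of this kind but no linear sections of small norm.
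\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

A Banach space is at once a linear space, a metric space and a uniform space, and one of the oldest themes of the nonlinear theory is to decide how much of the first structure is remembered by the other two. Two Banach spaces are \emph{uniformly homeomorphic} if there is a bijection between them which is uniformly continuous in both directions. A space $X$ is \emph{determined by its uniform structure} if every Banach space uniformly homeomorphic to $X$ is linearly isomorphic to $X$. P. Enflo proved that $\ell_2$ has this property \cite{Enflo}. M. Ribe found the first separable spaces which do not \cite{Ribe}, and uniformly convex examples followed in \cite{AL,JLS,Kalton} (see also \cite[Chapter 10]{BeL}, and \cite{OpenAI} for the recent separable example in the Lipschitz category).

For the classical reflexive sequence spaces, the known results go the other way. W. B. Johnson, J. Lindenstrauss and G. Schechtman showed in \cite{JLS} that $\ell_p$ is determined by its uniform structure for $1<p<\infty$, and that so are finite sums of such spaces whose exponents all lie strictly on the same side of $2$. N. Kalton and N. L. Randrianarivony extended this to every sum $\ell_{p_1}\oplus\ldots\oplus\ell_{p_n}$ with exponents in $(1,\infty)\setminus\{2\}$ (\cite[Theorem 5.3]{KR}). These proofs first rule out copies of $\ell_2$ and then appeal to linear theorems, such as the one in \cite{JO}, about subspaces of $L_p$ not containing $\ell_2$. They leave the following question.

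\begin{problem*}
Let $p\in(1,\infty)\setminus\{2\}$. Is $\ell_p\oplus\ell_2$ determined by its uniform structure?
\end{problem*}

This is the first of the two questions in \cite[Problem 1]{GLZ}, and it is recorded as open in the monograph \cite[Section 9.5]{BaL}. It is known that $\ell_p\oplus\ell_2$ is determined by its Lipschitz structure (see \cite[Table 1]{GLZ}), that a space uniformly homeomorphic to it is isomorphic to a complemented subspace of $L_p$ (see \cite{HM}), and that such a space cannot be $L_p$ itself \cite{KR}. In this paper we answer the question in the negative.

Our approach has a parallel in the work of B. M. Braga and G. Lancien \cite{BrL}. Their idea is that an error which is small compared with the norm of the point where it occurs may be treated as no error at all. Accordingly, they call two coarse Lipschitz maps $f$ and $g$ an \emph{asymptotic coarse Lipschitz equivalence} if $g\circ f$ and $f\circ g$ move each point $x$ by $o(\|x\|)$. They show that such errors disappear in ultrapowers, and that several rigidity theorems survive them. We allow a similar error for the opposite purpose. Instead of relaxing the condition that two maps be inverse to each other, we relax the condition that a map be additive.

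\begin{definition}\label{DefAL}
Let $C\geq1$, $\alpha\in(0,1]$ and $\delta\geq0$. A map $f:X\to Y$ between Banach spaces is \emph{$(C,\alpha,\delta)$-almost linear} if $f(\lambda x)=\lambda f(x)$ and $\|f(x)\|\leq C\|x\|$ for all $x\in X$ and $\lambda\in\R$, and
\[\|f(x)-f(x')-f(x-x')\|\leq\delta\|x-x'\|^\alpha\ \text{ whenever }\ \|x\|,\|x'\|\leq1.\]
\end{definition}

If $C$ is fixed and $\delta$ tends to $0$, such maps induce a bounded linear operator between ultraproducts, although none of them needs to be close to a linear map. This leaves enough room to prove our main result.

\begin{theoremi}[Proved in Section \ref{SecMain}]\label{ThmMain}
Let $p\in(1,\infty)\setminus\{2\}$. There are continuum many mutually nonisomorphic Banach spaces which are uniformly homeomorphic to $\ell_p\oplus\ell_2$.
\end{theoremi}

The homeomorphisms and their inverses have moduli of continuity bounded by $C(t+t^\alpha)$ for some $\alpha>0$. In particular they are coarse Lipschitz equivalences, so $\ell_p\oplus\ell_2$ is not determined by its coarse (or net) structure either. Together with the theorem of Kalton and Randrianarivony, this settles all finite sums of reflexive $\ell_p$ spaces.\footnote{The rigidity theorem \cite[Theorem 4.5]{BrL} is stated and proved for $2<p_1<\ldots<p_n$, although the introduction of that paper allows the exponent $2$. Corollary \ref{CorSums} shows that the strict inequality is needed when $n\geq2$.}

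\begin{corollaryi}\label{CorSums}
Let $n\geq2$ and $1<p_1<\ldots<p_n<\infty$. Then $\ell_{p_1}\oplus\ldots\oplus\ell_{p_n}$ is determined by its uniform structure if and only if none of the exponents equals $2$.
\end{corollaryi}

Theorem \ref{ThmMain} rests on a finite dimensional linear result. In its statement, $|\cdot|$ is the norm of $H$ and $\|\cdot\|_s$ is the norm of $L_s(\Omega;H)$.

\begin{theoremi}[Proved in Section \ref{SecQuot}]\label{ThmQuot}
For each $p\in(2,\infty)$ there is $C_p\geq1$ with the following property. For all $\eps>0$ and $\Lambda\geq1$, there are a finite probability space $\Omega$, a finite dimensional Hilbert space $H$, and a nonzero subspace $V$ of $L_2(\Omega;H)$, with orthogonal projection $R$, such that
\begin{enumerate}[(1)]
\item $\big\|\,|v|-\|v\|_2\big\|_2\leq\eps\|v\|_2$ for all $v\in V$,
\item there is an operator $A$ with $\|A\|_{L_p\to L_p}\leq C_p$ and $\|A-R\|_{L_2\to L_2}\leq\eps$, and
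\item every linear map $u:V\to L_p(\Omega;H)$ with $Ru=\Id_V$ has norm at least $\Lambda$.
\end{enumerate}
\end{theoremi}

Let us explain the role of the three conditions. Apply Theorem \ref{ThmQuot} along sequences $\eps_n\to0$ and $\Lambda_n\to\infty$, and consider the elements $(x_n)_n$ of the $\ell_p$-sum of the spaces $L_p(\Omega_n;H_n)$ for which $(R_nx_n)_n$ is square summable. This space has a natural quotient map onto $\ell_2$. By (3) that map has no bounded linear section, which cannot happen for $\ell_p\oplus\ell_2$. By (1), truncation provides almost linear sections on the tails. By (2), the space is complemented in $L_p$, so its finite dimensional heads can be absorbed by $\ell_p$ with uniform constants. On a large sphere we treat a long head linearly and the remaining tail almost linearly, and we let the head grow with the radius.

Several ingredients are classical. Changing a homeomorphism of spheres with the radius is Ribe's method \cite{Ribe}; the closest earlier constructions are those in \cite{JLS} and \cite{Kalton}, which also exploit the better behavior of far tails. The paths of isomorphisms come from the swindle used by N. Kuiper \cite{Kuiper}, the norms are of the type introduced by H. Rosenthal \cite{Rosenthal}, and the way in which $A$ produces a projection follows a device of Johnson \cite{Johnson}. Hilbertian quotients of $L_p$ without good linear sections go back, in dual form, to \cite{BDGJN}. The new point in Theorem \ref{ThmQuot} is that (2) can be had as well, with $C_p$ independent of both $\eps$ and $\Lambda$.

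\section{Preliminaries}

\subsection{Notation and linear tools}
All Banach spaces are real. The closed unit ball and the unit sphere of $X$ are $B_X$ and $S_X$, the symbol $\simeq$ denotes linear isomorphism, and $L_p=L_p[0,1]$. We say that $X$ is \emph{$\lambda$-complemented} in $Y$ if there are operators $i:X\to Y$ and $j:Y\to X$ with $ji=\Id_X$ and $\|i\|\|j\|\leq\lambda$, and \emph{complemented} if this holds for some $\lambda$. We use the following standard facts (see \cite{AK} for the first three).
\begin{enumerate}[(F1)]
\item Let $1<p<\infty$. If $\Omega$ is a separable probability space and $H$ is a separable Hilbert space, then $L_p(\Omega;H)$ is $\lambda$-complemented in $L_p$, with $\lambda$ depending only on $p$.
\item (Pitt) If $2<p<\infty$, every operator from a closed subspace of $\ell_p$ into $\ell_2$ is compact.
\item (Maurey) If $X$ has type $2$, there is $\lambda$ such that every operator $T$ from a subspace of $X$ into a Hilbert space extends to $X$ with norm at most $\lambda\|T\|$.
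\item (Rosenthal \cite{Rosenthal}) For $1\leq s<\infty$ there is $\lambda$ such that independent nonnegative random variables $\zeta_n$ satisfy $\|\sum_n\zeta_n\|_s\leq\lambda\max\{\sum_n\|\zeta_n\|_1,(\sum_n\|\zeta_n\|_s^s)^{1/s}\}$.
\end{enumerate}
The next two lemmas are well known. We include their proofs because we need uniform constants. In both, $1<p<\infty$ is fixed.

\begin{lemma}\label{LemAbsorb}
Let $F$ be the $\ell_p$-sum of a finite or infinite sequence of finite dimensional spaces which are $\lambda$-complemented in $L_p$. Then $F\oplus\ell_p\simeq\ell_p$, with a constant depending only on $\lambda$.
\end{lemma}

\begin{proof}
Each finite dimensional subspace of $L_p$ is contained in one which is $2$-isomorphic to some $\ell_p^k$. So the summands of $F$ are $2\lambda$-complemented in $\ell_p$, and hence so is $\ell_p(F)$. Write $\ell_p\simeq\ell_p(F)\oplus F'$ and use that $F\oplus_p\ell_p(F)$ is isometric to $\ell_p(F)$.
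\end{proof}

\begin{lemma}\label{LemSwindle}
For each $\lambda$ there is $\lambda'$ with the following property. If $F$ is $\lambda$-isomorphic to $\ell_p$ and $U$ is an automorphism of $F$ with $\|U^{\pm1}\|\leq\lambda$, then there is a $\lambda'$-Lipschitz path $(U_s)_{s\in[0,1]}$ of automorphisms of $F\oplus\ell_p$ such that $U_0=U\oplus\Id$, $U_1=\Id$ and $\|U_s^{\pm1}\|\leq\lambda'$.
\end{lemma}

\begin{proof}
Let $O_s$ be the rotation of $F\oplus F$ by the angle $\pi s/2$. The operators
\[\Gamma_s(U)=(U\oplus\Id)O_s(U^{-1}\oplus\Id)O_s^{-1}\]
join $\Id$ to $U\oplus U^{-1}$. Identify $\ell_p$ with $\ell_p(F)$, so that $U\oplus\Id$ becomes the diagonal operator $(U,\Id,\Id,\ldots)$. Using $\Gamma_s(U^{-1})$ on the pairs of coordinates $(2,3),(4,5),\ldots$, we reach $(U,U^{-1},U,\ldots)$. Using then $\Gamma_{1-s}(U)$ on the pairs $(1,2),(3,4),\ldots$, we reach the identity.
\end{proof}

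\subsection{Basic properties of almost linear maps}
Let $f:X\to Y$ be $(C,\alpha,\delta)$-almost linear. Then
\begin{equation}\label{EqHolder}
\|f(x)-f(x')\|\leq C\|x-x'\|+\delta\|x-x'\|^\alpha\ \text{ for all }\ x,x'\in B_X,
\end{equation}
and homogeneity gives
\begin{equation}\label{EqAdd}
\|f(x+y)-f(x)-f(y)\|\leq\delta(\|x\|+\|y\|)\ \text{ for all }\ x,y\in X.
\end{equation}
It also follows from homogeneity that composing $f$ on either side with an operator of norm at most $\lambda\geq1$ yields a $(\lambda C,\alpha,\lambda\delta)$-almost linear map. When almost linear maps with the same $\alpha$ are added, their constants $C$ add up, and so do their constants $\delta$. We use these remarks freely.

\section{Almost linear maps and uniform homeomorphisms}

This section contains the nonlinear part of the argument. We first adapt Ribe's gluing method to almost linear maps. Then we deduce a criterion in which only the tails of a decomposition have to be matched.

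\begin{proposition}\label{PropGlue}
Let $(f_s)_{s\geq0}$ be bijections from a Banach space $X$ onto a Banach space $Y$. Suppose there are $C\geq1$ and $\alpha\in(0,1]$ such that $f_s$ and $f_s^{-1}$ are $(C,\alpha,C2^{-s})$-almost linear and
\[\|f_s(x)-f_{s'}(x)\|\leq C|s-s'|\|x\|,\qquad \|f_s^{-1}(y)-f_{s'}^{-1}(y)\|\leq C|s-s'|\|y\|\]
for all $s,s'\geq0$, $x\in X$ and $y\in Y$. Then $X$ and $Y$ are uniformly homeomorphic.
\end{proposition}

\begin{proof}
For $u\in S_X$ we have $\|f_s(u)\|\geq1/C$. Put $g_s(u)=f_s(u)/\|f_s(u)\|$. By homogeneity, $g_s$ is a bijection from $S_X$ onto $S_Y$ whose inverse is obtained in the same way from $f_s^{-1}$. Let $s(a)=\log_2(1+a)$ and define
\[F(au)=a\,g_{s(a)}(u)\ \text{ for }\ a\geq0,\ u\in S_X.\]
This is a norm preserving bijection and its inverse has the same form, so it suffices to estimate $F$.

Let $0\leq a\leq a'$, let $u,u'\in S_X$, and put $t=\|au-a'u'\|$. Then $a'-a\leq t$, $a\|u-u'\|\leq2t$ and $a(s(a')-s(a))\leq2t$. Normalization is $2C$-Lipschitz on vectors of norm at least $1/C$. Hence, by \eqref{EqHolder},
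\begin{align*}
\|F(a'u')-F(au)\|&\leq t+a\|g_{s(a')}(u')-g_{s(a)}(u')\|+a\|g_{s(a)}(u')-g_{s(a)}(u)\|\\
&\leq t+4C^2t+2C^2\Big(2t+\frac{a^{1-\alpha}}{1+a}(2t)^\alpha\Big)\leq9C^2(t+t^\alpha).\qedhere
\end{align*}
\end{proof}

\begin{theorem}\label{ThmCriterion}
Let $1<p<\infty$, let $(G_n)_{n\geq1}$ be finite dimensional normed spaces, and let $Y$ and $Z$ be the completions of their algebraic direct sum under two norms. Suppose there are $C\geq1$, $\alpha\in(0,1]$ and maps $\tau_n:G_n\to G_n$ such that
\begin{enumerate}[(a)]
\item $(G_n)_n$ is a $1$-unconditional decomposition of both $Y$ and $Z$, and on each $G_n$ both norms are $C$-equivalent to the norm of $G_n$,
\item $Y$ and $Z$ are complemented in $L_p$,
\item $\tau_n$ is $(C,\alpha,C2^{-n})$-almost linear and $\tau_n(z+\lambda\tau_n(z))=\tau_n(z)$ for all $z\in G_n$ and $\lambda\in\R$, and
\item for every finitely supported $z=(z_n)_n$,
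\[\|(z_n+\tau_n(z_n))_n\|_Z\leq C\|z\|_Y\ \text{ and }\ \|(z_n-\tau_n(z_n))_n\|_Y\leq C\|z\|_Z.\]
\end{enumerate}
Then $Y\oplus\ell_p$ and $Z\oplus\ell_p$ are uniformly homeomorphic.
\end{theorem}

\begin{proof}
For $N\geq0$, let $Y_N$ be the span of $G_1,\ldots,G_N$ in $Y$ and let $Y^N$ be the closed span of the remaining blocks. Define $Z_N$ and $Z^N$ likewise. Below, $C'$ denotes constants independent of $N$, and ``uniformly'' means with such constants.

By (c), $\Id+\lambda\tau_n$ is a bijection of $G_n$ with inverse $\Id-\lambda\tau_n$. Condition (d), applied to finite segments of a convergent series, shows that
\[\Psi_N:Y^N\to Z^N,\qquad\Psi_N(z)=(z_n+\tau_n(z_n))_{n>N},\]
is a well defined bijection. Adding the defects of the blocks, we see that $\Psi_N$ and $\Psi_N^{-1}$ are $(C',\alpha,C'2^{-N})$-almost linear.

By (a) and (b), the spaces $Y_N$ and $Z_N$ are uniformly complemented in $L_p$. So Lemma \ref{LemAbsorb} gives isomorphisms $T_N:Y_N\oplus\ell_p\to Z_N\oplus\ell_p$ with $\|T_N^{\pm1}\|\leq C'$. We define bijections
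\[f_s:Y\oplus\ell_p\oplus\ell_p\to Z\oplus\ell_p\oplus\ell_p\]
for $s\in[N,N+1]$ in two steps. For $s\in[N,N+\frac12]$, split the domain as $(Y_N\oplus\ell_p)\oplus G_{N+1}\oplus\ell_p\oplus Y^{N+1}$ and put
\[f_s=T_N\oplus\big(\Id+(2N+1-2s)\tau_{N+1}\big)\oplus\Id\oplus\Psi_{N+1}.\]
Next, $U=T_{N+1}^{-1}(T_N\oplus\Id_{G_{N+1}})$ is an automorphism of $F=Y_{N+1}\oplus\ell_p$. By (a), $\|U^{\pm1}\|\leq C'$, and $F$ is uniformly isomorphic to $\ell_p$. Let $(U_s)_s$ be given by Lemma \ref{LemSwindle}. For $s\in[N+\frac12,N+1]$, split the domain as $(F\oplus\ell_p)\oplus Y^{N+1}$ and put
\[f_s=\big((T_{N+1}\oplus\Id)U_{2s-2N-1}\big)\oplus\Psi_{N+1}.\]
The two definitions agree at $N+\frac12$, and at $N+1$ we obtain $T_{N+1}\oplus\Id\oplus\Psi_{N+1}$, which is where the next interval starts.

All the splittings have uniform constants, and on $[N,N+1]$ only the maps $\tau_n$ with $n>N$ occur. So $f_s$ and $f_s^{-1}$ are $(C',\alpha,C'2^{-s})$-almost linear. On each half interval both are uniformly Lipschitz in $s$, in the sense of Proposition \ref{PropGlue}. That proposition finishes the proof, since $\ell_p\oplus\ell_p\simeq\ell_p$.
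\end{proof}

\section{Hilbertian quotients of $L_p$ and their sections}\label{SecQuot}

In this section we prove Theorem \ref{ThmQuot} and derive the almost linear maps which come with it. Throughout, $p\in(2,\infty)$, $q$ is its conjugate exponent, and $r$ is a fixed number with
\[2<r<\min\{p,4\}.\]
We first build an example in which $A$ has norm $1+O(\eta)$, while the norm of every linear section exceeds $1$ by a large multiple of $\eta$. The theorem follows by taking a tensor power of order $1/\eta$. For this reason all estimates are proved with coefficients in an arbitrary finite dimensional Hilbert space $K$. Tensor products are Hilbertian, an operator and its tensor product with $\Id_K$ are denoted by the same letter, and $\langle a,\phi\rangle\in K$ is the contraction of $a\in\R^d\otimes K$ with $\phi\in\R^d$.

\subsection{The building block}

\begin{lemma}\label{LemFrame}
For each $M\in\N$ there are $d\in\N$ and $M$ orthonormal bases of $\R^d$ whose union $(\phi_i)_{i=1}^{Md}$ satisfies
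\[\sum_i|\langle a,\phi_i\rangle|^2=M|a|^2\ \text{ and }\ \sum_i|\langle a,\phi_i\rangle|^s\leq2|a|^s\]
for all $s\geq r$, all $K$ and all $a\in\R^d\otimes K$.
\end{lemma}

\begin{proof}
The identity is Parseval's. For the inequality, it suffices to treat $s=r$ and, by the triangle inequality in $\ell_{r/2}$, $K=\R$. Rotate the standard basis of $\R^2$ by the angles $l\pi/(2M)$, $0\leq l<M$, and take the $k$-th tensor power of each of these bases. Vectors from two different bases then have inner product at most $\mu=\cos^k(\pi/(2M))$ in absolute value. Let $|a|=1$ and $\delta>0$. At most $M\delta^{-2}$ indices satisfy $|\langle a,\phi_i\rangle|>\delta$, and the Gram matrix of the corresponding vectors has norm at most $1+\mu M\delta^{-2}$. Hence
\[\sum_i|\langle a,\phi_i\rangle|^r\leq1+\mu M\delta^{-2}+M\delta^{r-2}.\]
Choose $\delta$ small and then $k$ large.
\end{proof}

The block depends on the following data, chosen in this order: an integer $L\geq2$, a number $t>1$, an integer $M\geq t^{L(p-2)}$, a family $(\phi_i)_{i=1}^{Md}$ as in Lemma \ref{LemFrame}, and an integer $m$. Put
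\[\eta=\frac1m,\qquad\theta=t^{1-p/r},\qquad\kappa=1-\frac1L,\]
\[\rho_j=\eta Mt^{j(2-p)},\qquad\rho=\sum_{j=1}^L\rho_j,\qquad c=(1+\rho)^{-1/2}.\]
As $\rho\leq\eta LM$, we can and always do take $m$ so large that
\begin{equation}\label{EqM}
\eta LMd<1,\qquad\rho\leq L^{-2}\quad\text{ and }\quad\rho^2\leq\eta.
\end{equation}

Let $\Omega_0$ consist of the pairs $(i,j)$, with $1\leq i\leq Md$ and $1\leq j\leq L$, and of one more point $*$. The pair $(i,j)$ has probability $\eta t^{-jp}$, and $*$ carries the remaining mass. We call $\Omega_0^j=\{(i,j)\mid i\leq Md\}$ the \emph{$j$-th level}. Let $H_0=\R^d\oplus_2\R$. A function $f:\Omega_0\to H_0\otimes K$ is written $f=(f_1,f_2)$, where $f_1$ takes values in $\R^d\otimes K$ and $f_2$ in $K$.

For $a\in\R^d\otimes K$, define $\xi a:\Omega_0\to K$ by $\xi a(i,j)=t^j\langle a,\phi_i\rangle$ and $\xi a(*)=0$. By Lemma \ref{LemFrame},
\begin{equation}\label{EqXi}
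\int_{\Omega_0^j}|\xi a|^2=\rho_j|a|^2,\qquad\int_{\Omega_0^j}|\xi a|^p\leq2\eta|a|^p,\qquad\|\xi a\|_r^r\leq2L\theta^r\eta|a|^r.
\end{equation}
For $h:\Omega_0\to K$, define the shifted function $h^+$ by $h^+(i,j)=t\,h(i,j-1)$ for $j\geq2$, and $h^+=0$ elsewhere. Then $\|h^+\|_s\leq t^{1-p/s}\|h\|_s$ for all $s$, so
\begin{equation}\label{EqShift}
\|h^+\|_p\leq\|h\|_p,\qquad\|h^+\|_r\leq\theta\|h\|_r,\qquad\|h^+\|_2\leq\theta\|h\|_2.
\end{equation}
Notice that $(\xi a)^+=\xi a$ on the levels $2,\ldots,L$. Finally, put
\[J_0a=c\,(a,\xi a),\qquad R_0=J_0J_0^*,\qquad Sf=(0,f_2^+),\]
\[A_0=R_0+\kappa(\Id-R_0)S(\Id-R_0),\]
where the first component of $J_0a$ is a constant function. By \eqref{EqXi}, $J_0$ is an isometry from $\R^d\otimes K$ into $L_2(\Omega_0;H_0\otimes K)$, and $R_0$ is the orthogonal projection onto its range.

\begin{remark}
Here is the picture behind these formulas. The function $J_0\phi_i$ has one peak on each of the $L$ levels, and each peak contributes about $\eta$ to $\|J_0\phi_i\|_p^p$. A nonlinear map can cut these peaks at little cost in $L_2$. A linear map would have to cut them for all $i$ at once, which is too expensive when $M$ is large. The operator $A_0$ creates, in effect, only the peak on the first level; it copies the others from its input, one level up.
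\end{remark}

\begin{lemma}\label{LemFlat}
For all $a\in\R^d\otimes K$, we have $\|J_0a\|_1\geq(1-2L\theta^r\eta)|a|$.
\end{lemma}

\begin{proof}
Since $2<r<4$, we have $(1+s^2)^{1/2}\geq1+s^2/2-s^r$ for all $s\geq0$. So, if $|a|=1$, then $\|J_0a\|_1\geq c(1+\rho/2)-\|\xi a\|_r^r$. Now use that $c(1+\rho/2)\geq1$, and \eqref{EqXi}.
\end{proof}

The next lemma will provide the lower bound for linear sections.

\begin{lemma}\label{LemWitness}
If $t$ is large enough, and then $M$ is large enough, there are functions $b_i:\Omega_0\to H_0$, $1\leq i\leq Md$, such that
\[J_0a=\frac1M\sum_i\langle a,\phi_i\rangle b_i\ \text{ for all }a\in\R^d,\quad\text{ and }\quad\|b_i\|_q\leq\exp\Big(\eta-\frac{L\eta}{2p}\Big).\]
\end{lemma}

\begin{proof}
Let $s_j=t^{j(p-2)}/M$, so that $0<s_j\leq s_L\leq1$ and $s_j\rho_j=\eta$. Put $b_i=c\,(\phi_i,\beta_i)$, where $\beta_i(*)=0$ and
\[\beta_i(k,j)=t^j\big((1-s_j)\langle\phi_i,\phi_k\rangle+s_jM\mathbf 1_{\{k=i\}}\big).\]
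The formula for $J_0a$ follows from $\sum_i\langle a,\phi_i\rangle\phi_i=Ma$.

At the points $(k,j)$ with $k\neq i$, we use $(1+\beta_i^2)^{q/2}\leq1+\frac q2\beta_i^2$. The integral of $\beta_i^2$ over these points of the $j$-th level is at most $(1-s_j)^2\rho_j=\rho_j-2\eta+s_j\eta$. At $(i,j)$, we use $(1+\beta_i^2)^{q/2}\leq1+\beta_i^q$ and $0\leq\beta_i\leq t^j+t^{j(p-1)}$. Since $(p-1)q=p$, this point contributes at most $\eta(1+t^{2-p})^q$ to the integral of $|\beta_i|^q$. Therefore
\[\int(1+\beta_i^2)^{q/2}\leq1+\frac q2\rho-L\eta\Big(q-\frac q2s_L-(1+t^{2-p})^q\Big).\]
For $t$ large, and then $M$ large, the last bracket is at least $(q-1)/2$. Also, $c^q\leq\exp(-\frac q2\rho+\frac q4\rho^2)$. Hence $\|b_i\|_q^q\leq\exp(\frac q4\rho^2-\frac{q-1}2L\eta)$, and we conclude by \eqref{EqM}.
\end{proof}

\subsection{The technical norm estimate}
The essential feature of the following bound is that its constant does not depend on $L$.

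\begin{proposition}\label{PropNorm}
If $t$ is large enough, depending only on $p$, $r$ and $L$, then
\[\|A_0f\|_p^p\leq(1+2^{p+4}\eta)\|f\|_p^p\]
for all $K$ and all $f:\Omega_0\to H_0\otimes K$.
\end{proposition}

\begin{proof}
We may assume that $\|f\|_2=1$. Let $a=J_0^*f$, $w=f-J_0a$ and $g=A_0f$, and put
\[D=\|w\|_2^2=1-|a|^2,\qquad P=\|f_2\|_p^p,\qquad\Sigma=D+P+\eta,\qquad\gamma=\frac1{6L}.\]
In this proof, $C$ denotes constants depending only on $p$, $r$ and $L$. Recall that $\theta\to0$ as $t\to\infty$.

\begin{claim}\label{ClaimUp}
For large $t$, we have $\|g\|_p^p\leq|a|^p+\kappa P+2^{p+3}\eta+2\gamma\Sigma$.
\end{claim}

\begin{proof}
Put $b=a-\kappa J_0^*Sw$. Then $g=J_0b+\kappa Sw$, that is,
\[g_1=cb\quad\text{ and }\quad g_2=c\,\xi b+\kappa w_2^+.\]
By orthogonality and \eqref{EqShift}, $\|g\|_2^2\leq|a|^2+\theta^2D\leq1$. In particular,
\begin{equation}\label{EqG2}
c|b|\leq1\quad\text{ and }\quad\|g\|_2^p\leq|a|^p+\tfrac p2\theta^2D.
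\end{equation}

For $0\leq\lambda\leq1$ and $s\geq0$, we have
\[(\lambda^2+s^2)^{p/2}\leq\lambda^p+\tfrac p2\lambda^{p-2}s^2+(1+\gamma)s^p+Cs^r.\]
Indeed, if $s<\lambda$, the remainder in Taylor's formula is at most $C\lambda^{p-4}s^4\leq Cs^r$. If $s\geq\lambda$, the left hand side is at most $(1+\gamma)s^p+C\lambda^p$, and $\lambda^p\leq s^r$. We integrate this inequality with $\lambda=c|b|$ and $s=|g_2|$. Since $\lambda^p+\frac p2\lambda^{p-2}\|g_2\|_2^2\leq(\lambda^2+\|g_2\|_2^2)^{p/2}$ by convexity, we obtain
\begin{equation}\label{EqGp}
\|g\|_p^p\leq\|g\|_2^p+(1+\gamma)\|g_2\|_p^p+C\|g_2\|_r^r.
\end{equation}

Let us estimate $\|g_2\|_p$. The function $g_2$ vanishes at $*$ and equals $\xi(cb)$ on the first level. On the other levels $w_2^+=f_2^+-c\,\xi a$, so there
\[g_2=\kappa f_2^++\frac1L\,\xi a',\quad\text{ where }\ a'=cL(b-\kappa a).\]
The first component of $Sw$ is zero, so $|b-a|\leq\rho^{1/2}\|Sw\|_2\leq1/L$ by \eqref{EqXi} and \eqref{EqM}. Hence $|a'|\leq2$. As $\kappa+1/L=1$, convexity together with \eqref{EqXi} and \eqref{EqShift} gives
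\begin{equation}\label{EqG2p}
\|g_2\|_p^p\leq2\eta+\kappa P+\frac1L\cdot2L\eta\cdot2^p\leq\kappa P+2^{p+2}\eta.
\end{equation}

Finally, $\|w_2\|_r^r\leq\|w_2\|_2^2+\|w_2\|_p^p\leq D+2^p(P+2L\eta)$. So \eqref{EqXi} and \eqref{EqShift} yield
\begin{equation}\label{EqG2r}
\|g_2\|_r^r\leq2^r\big(\|\xi(cb)\|_r^r+\theta^r\|w_2\|_r^r\big)\leq C\theta^r\Sigma.
\end{equation}
Insert \eqref{EqG2}, \eqref{EqG2p} and \eqref{EqG2r} in \eqref{EqGp}, and take $\theta$ small.
\end{proof}

\begin{claim}\label{ClaimLow}
For large $t$, we have $\|f\|_p^p\geq|a|^p+P-\gamma\Sigma$.
\end{claim}

\begin{proof}
Let $\beta\in(0,1)$ satisfy $4\beta^{p-2}=\gamma/2$. Write $f=f'+f''$, where $f''=(0,f_2\mathbf 1_{\{|f_2|>\beta\}})$. The two summands are pointwise orthogonal, so $|f|^p\geq|f'|^p+|f''|^p$. Moreover, $\|f'\|_p\geq\|f'\|_2\geq|a|-|J_0^*f''|$. As $|a|\leq1$, it follows that
\begin{equation}\label{EqLow}
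\|f\|_p^p\geq|a|^p-p|J_0^*f''|+P-\int_{\{|f_2|\leq\beta\}}|f_2|^p.
\end{equation}
Let $r'$ be the conjugate exponent of $r$. Then $\|f''\|_{r'}^{r'}\leq\beta^{r'-p}P$. By H\"older's inequality and \eqref{EqXi},
\[|J_0^*f''|\leq\|f''\|_{r'}\sup_{|a'|=1}\|\xi a'\|_r\leq C\theta P^{1/r'}\eta^{1/r}\leq C\theta\Sigma.\]
At every point, $|f_2|\leq2|w_2|$ or $|f_2|\leq2|\xi a|$. Therefore, where $|f_2|\leq\beta$, we have $|f_2|^p\leq4\beta^{p-2}|w_2|^2+2^r|\xi a|^r$. So the integral in \eqref{EqLow} is at most $\frac\gamma2D+C\theta^r\eta$, and the claim follows for small $\theta$.
\end{proof}

We also have the trivial bound $\|f\|_p^p\geq1\geq|a|^p+D$. Averaging it and Claim \ref{ClaimLow}, with weights $\frac1{2L}$ and $1-\frac1{2L}$, gives
\[\|f\|_p^p\geq|a|^p+\kappa P+\frac{D+P}{2L}-\gamma\Sigma.\]
Since $3\gamma=\frac1{2L}$, Claim \ref{ClaimUp} now shows that
\[\|g\|_p^p-\|f\|_p^p\leq2^{p+3}\eta+3\gamma\Sigma-\frac{D+P}{2L}\leq2^{p+4}\eta.\]
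As $\|f\|_p\geq1$, we are done.
\end{proof}

\subsection{Tensor powers}

\begin{proof}[Proof of Theorem \ref{ThmQuot}]
We may assume that $\eps<1$. Choose $L\geq2$ with $\exp(\frac L{2p}-1)\geq\Lambda$. Choose $t$ as required by Lemma \ref{LemWitness} and Proposition \ref{PropNorm}, and such that $\theta\leq\eps$ and $4L\theta^r\leq\eps^2$. Then choose $M$, $(\phi_i)_i$ and $m=1/\eta$. Let $\Omega=\Omega_0^m$ and $H=H_0^{\otimes m}$, so that $L_2(\Omega;H)=L_2(\Omega_0;H_0)^{\otimes m}$. Put
\[J=J_0^{\otimes m},\qquad R=R_0^{\otimes m}=JJ^*,\qquad A=A_0^{\otimes m},\]
and let $V$ be the range of the isometry $J$.

(1) Apply Lemma \ref{LemFlat} to one variable at a time, with $K$ the tensor product of the other factors. If $v\in V$ and $\|v\|_2=1$, we get $\|v\|_1\geq(1-2L\theta^r\eta)^m\geq1-2L\theta^r$. Hence $\||v|-1\|_2^2=2-2\|v\|_1\leq\eps^2$.

(2) The operator $A$ is a product of $m$ operators. Once the other variables are fixed, each of them acts as $A_0$ on $L_p(\Omega_0;H_0\otimes K)$, with $K=H_0^{\otimes(m-1)}$. By Proposition \ref{PropNorm} and Fubini's theorem,
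\[\|A\|_{L_p\to L_p}^p\leq(1+2^{p+4}\eta)^m\leq\exp(2^{p+4}).\]
On $L_2$, the operator $A_0$ is the orthogonal sum of the identity on the range of $R_0$ and of an operator of norm at most $\theta$. So $A$ is the orthogonal sum of $\Id_V$ and of operators of norm at most $\theta$. Thus $\|A-R\|_{L_2\to L_2}\leq\eps$.

(3) For $\bar\imath=(i_1,\ldots,i_m)$, let $\phi_{\bar\imath}=\phi_{i_1}\otimes\ldots\otimes\phi_{i_m}$ and $b_{\bar\imath}=b_{i_1}\otimes\ldots\otimes b_{i_m}$. By Lemma \ref{LemWitness},
\[J^*f=M^{-m}\sum_{\bar\imath}\langle f,b_{\bar\imath}\rangle\phi_{\bar\imath}\quad\text{ and }\quad\|b_{\bar\imath}\|_q\leq\exp\Big(1-\frac L{2p}\Big)\leq\frac1\Lambda.\]
If $Ru=\Id_V$, then $J^*uJ$ is the identity of $(\R^d)^{\otimes m}$. Taking traces, we find that
\[d^m=M^{-m}\sum_{\bar\imath}\langle uJ\phi_{\bar\imath},b_{\bar\imath}\rangle\leq M^{-m}(Md)^m\,\frac{\|u\|}\Lambda.\]
So $\|u\|\geq\Lambda$.
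\end{proof}

\subsection{Almost linear sections and projections}
Let $\Omega$, $H$, $V$ and $R$ be as in Theorem \ref{ThmQuot}, with $\eps\leq1/2$. The space $V$ always carries the norm $\|\cdot\|_2$. In this subsection we use only condition (1). It implies that
\begin{equation}\label{EqR}
\|v\|_2\leq2\|v\|_1\ \text{ for }v\in V,\quad\text{ and }\quad\|Rf\|_2\leq\|f\|_1+\eps\|f\|_2\ \text{ for all }f.
\end{equation}

\begin{proposition}\label{PropSections}
There are
\begin{enumerate}[(i)]
\item a $(1,\frac1p,4\eps^{1/p})$-almost linear map $\sigma:V\to L_p(\Omega;H)$ with $\|R\sigma(v)-v\|_2\leq\eps\|v\|_2$ for all $v\in V$, and
\item a $(2,\frac14,8\eps^{(q-1)/2})$-almost linear map $\pi:L_q(\Omega;H)\to V$ with $\|\pi(v)-v\|_2\leq\eps\|v\|_2$ for all $v\in V$.
\end{enumerate}
\end{proposition}

\begin{proof}
For $\lambda\geq0$, let $[f]_\lambda$ be the composition of $f$ with the radial retraction of $H$ onto $\lambda B_H$. Pointwise, $|[f]_\lambda-[f']_{\lambda'}|\leq|f-f'|+|\lambda-\lambda'|$.

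(i) Put $\sigma(v)=[v]_{\|v\|_2}$. This map is homogeneous, $\|\sigma(v)\|_\infty\leq\|v\|_2$, and $\|\sigma(v)-v\|_2\leq\eps\|v\|_2$ by (1). Let $v,v'\in B_V$ and $\Delta=\sigma(v)-\sigma(v')-\sigma(v-v')$. Then $\|\Delta\|_\infty\leq4$ and $\|\Delta\|_2\leq\min\{4\eps,3\|v-v'\|_2\}$. Hence
\[\|\Delta\|_p^p\leq4^{p-2}\|\Delta\|_2^2\leq4^p\eps\|v-v'\|_2.\]

(ii) Put $\hat y=[y]_{\eps^{-2}\|y\|_q}$ and $\pi(y)=R\hat y$. This map is homogeneous. Since $\|\hat y\|_2^2\leq\|\hat y\|_\infty\|\hat y\|_1\leq\eps^{-2}\|y\|_q^2$, \eqref{EqR} gives $\|\pi(y)\|_2\leq2\|y\|_q$. For $v\in V$ we have $\eps^{-2}\|v\|_q\geq\|v\|_2$, so $\|\pi(v)-v\|_2\leq\|\sigma(v)-v\|_2\leq\eps\|v\|_2$.

Chebyshev's inequality yields
\[\|y-\hat y\|_1\leq\eps^{2(q-1)}\|y\|_q\quad\text{ and }\quad\|\hat y-\hat z\|_1\leq2\|y-z\|_q.\]
For the second estimate, assume that $\|y\|_q\leq\|z\|_q$. Raising the truncation level of $y$ to that of $z$ changes the result by at most $\eps^{-2}\|y-z\|_q$, and only on a set of measure at most $\eps^{2q}$. Replacing then $y$ by $z$ costs at most $\|y-z\|_1$.

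Now let $\|y\|_q,\|z\|_q\leq1$ and $\Delta=\hat y-\hat z-\widehat{y-z}$. Then $\|\Delta\|_\infty\leq4\eps^{-2}$ and $\|\Delta\|_1\leq\min\{4\eps^{2(q-1)},3\|y-z\|_q\}$. By \eqref{EqR},
\[\|R\Delta\|_2\leq\|\Delta\|_1+2\|\Delta\|_1^{1/2}\leq4\|\Delta\|_1^{1/2}\leq8\eps^{(q-1)/2}\|y-z\|_q^{1/4}.\qedhere\]
\end{proof}

Subspaces of $V$ of moderate dimension do have good linear sections. This will allow us to tell our examples apart.

\begin{lemma}\label{LemLift}
Let $W$ be a $k$-dimensional subspace of $V$. There is a linear map $u:W\to L_p(\Omega;H)$ with $Ru=\Id_W$ and $\|u\|\leq2\sqrt k$. If $4\eps^{1/p}\leq1/k$, there is such a map with $\|u\|\leq4$.
\end{lemma}

\begin{proof}
The adjoint of $R:L_p(\Omega;H)\to V$ is the inclusion of $V$ in $L_q(\Omega;H)$. So, by \eqref{EqR}, each $v\in V$ has a preimage of norm at most $2\|v\|_2$. Lifting an orthonormal basis $(w_i)_{i=1}^k$ of $W$ gives the first assertion. For the second, let $uw_i=\sigma(w_i)+z_i$, where $Rz_i=w_i-R\sigma(w_i)$ and $\|z_i\|_p\leq2\eps$. If $w=\sum_ia_iw_i$ has norm one, almost linearity applied to consecutive partial sums gives $\|\sum_ia_i\sigma(w_i)-\sigma(w)\|_p\leq4k\eps^{1/p}\leq1$. Hence $\|uw\|_p\leq2+2\eps\sqrt k\leq4$.
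\end{proof}

\section{Spaces uniformly homeomorphic to $\ell_p\oplus\ell_2$}\label{SecMain}

We now assemble the examples. We keep $p\in(2,\infty)$ and its conjugate $q$; the examples for exponents smaller than $2$ will be the duals of those built here.

\subsection{The spaces}
We apply Theorem \ref{ThmQuot} recursively. At step $n\geq1$, put
\[d_n=1+\sum_{l<n}\dim V_l,\qquad\Lambda_n=nd_n,\qquad\delta_n=2^{-n}/d_n,\]
and choose $\eps_n>0$ such that $\eps_n$, $4\eps_n^{1/p}$ and $8\eps_n^{(q-1)/2}$ are all at most $\delta_n$. Let $\Omega_n$, $H_n$, $V_n$, $R_n$ and $A_n$ be given by Theorem \ref{ThmQuot} for $\eps_n$ and $\Lambda_n$, and let $\sigma_n$ and $\pi_n$ be given by Proposition \ref{PropSections}. Set
\[E_n=L_p(\Omega_n;H_n)\quad\text{ and }\quad G_n=E_n\oplus_pV_n.\]

Let $I\subset\N$ be infinite. Let $G_I$ be the $\ell_p$-sum of $(G_n)_{n\in I}$, and let $W_I\simeq\ell_2$ be the $\ell_2$-sum of $(V_n)_{n\in I}$. By (F1) and Lemma \ref{LemAbsorb}, $G_I\oplus\ell_p\simeq\ell_p$. For finitely supported $z=(x_n,v_n)_{n\in I}$, define
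\begin{align*}
\|z\|_{Y_I}&=\max\big\{\|z\|_{G_I},\ \|(R_nx_n+v_n)_n\|_{W_I}\big\},\\
\|z\|_{Z_I}&=\max\big\{\|z\|_{G_I},\ \|(R_nx_n)_n\|_{W_I}\big\}.
\end{align*}
Let $Y_I$ and $Z_I$ be the completions. Our examples are the spaces
\[X_I=Z_I\oplus\ell_p\]
and their duals.

\begin{proposition}\label{PropCompl}
We have $Y_I\oplus\ell_p\simeq\ell_p\oplus\ell_2$, and both $Y_I$ and $Z_I$ are complemented in $L_p$.
\end{proposition}

\begin{proof}
Since $p>2$ and $\|R_nx\|_2\leq\|x\|_p$, the map $z\mapsto((x_n)_n,(R_nx_n+v_n)_n)$ is an isomorphism from $Y_I$ onto $(\bigoplus_{n\in I}E_n)_{\ell_p}\oplus W_I$. The statements about $Y_I$ follow from (F1) and Lemma \ref{LemAbsorb}.

Let $\mathcal L=L_p(\prod_{n\in I}\Omega_n;(\bigoplus_{n\in I}H_n)_{\ell_2})$. As $\mathcal L\oplus G_I$ is complemented in $L_p$, it suffices to show that $Z_I$ is complemented in $\mathcal L\oplus G_I$. Define
\[i:Z_I\to\mathcal L\oplus G_I,\qquad i(z)=\big((A_nx_n)_n,\,z\big),\]
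where $A_nx_n$ is regarded as a function of the $n$-th variable. By condition (2),
\[\|A_nx_n\|_p\leq C_p\|x_n\|_p\quad\text{ and }\quad\|A_nx_n\|_2\leq\|R_nx_n\|_2+2^{-n}\|x_n\|_p.\]
So $i$ is bounded, by (F4) applied to $\zeta_n=|A_nx_n|^2$ and $s=p/2$.

For $F=(F_n)_n\in\mathcal L$, let $\bar F_n\in E_n$ be obtained from $F_n$ by integrating out all the variables except the $n$-th. Define
\[j:\mathcal L\oplus G_I\to Z_I,\qquad j(F,z)=(\bar F_n+x_n-A_nx_n,\,v_n)_n.\]
We have $\sum_n\|\bar F_n\|_p^p\leq\|F\|_p^p$ and $\sum_n\|\bar F_n\|_2^2\leq\|F\|_p^2$. Also, $R_n(\Id-A_n)=R_n(R_n-A_n)$, so $\|R_n(x_n-A_nx_n)\|_2\leq2^{-n}\|x_n\|_p$. Hence $j$ is bounded, and clearly $ji=\Id$.
\end{proof}

\subsection{The homeomorphisms}

\begin{theorem}\label{ThmHomeo}
For every infinite $I\subset\N$, the space $X_I$ is uniformly homeomorphic to $\ell_p\oplus\ell_2$, and $X_I^*$ is uniformly homeomorphic to $\ell_q\oplus\ell_2$.
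\end{theorem}

\begin{proof}
We enumerate $I$ increasingly and apply Theorem \ref{ThmCriterion} twice. Condition (a) is clear for $Y_I$ and $Z_I$, and (b) is Proposition \ref{PropCompl}. As these spaces are reflexive, both conditions pass to their duals, with $q$ in place of $p$.

For the first statement, let $\tau_n(x,v)=(\sigma_n(v),0)$. Condition (c) follows from Proposition \ref{PropSections} and from the fact that adding a multiple of $\tau_n(x,v)$ does not change $v$. The maps $\Id\pm\tau_n$ at most double the norm of $G_n$. Moreover, up to errors of norm at most $2^{-n}\|v\|_2$, the vector $R_n(x+\sigma_n(v))$ equals $R_nx+v$, and $R_n(x-\sigma_n(v))+v$ equals $R_nx$. This gives (d). So $X_I$ is uniformly homeomorphic to $Y_I\oplus\ell_p\simeq\ell_p\oplus\ell_2$.

For the second statement, we have $G_n^*=L_q(\Omega_n;H_n)\oplus_qV_n$. By the Hahn--Banach theorem, a finitely supported $z^*=(z_n^*)_n$ satisfies
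\begin{align*}
\|z^*\|_{Z_I^*}&=\inf\big\{\|(y_n,v_n)_n\|_{G_I^*}+\|(h_n)_n\|_{W_I}\ \big|\ z_n^*=(y_n,v_n)+(h_n,0)\big\},\\
\|z^*\|_{Y_I^*}&=\inf\big\{\|(y_n,v_n)_n\|_{G_I^*}+\|(h_n)_n\|_{W_I}\ \big|\ z_n^*=(y_n,v_n)+(h_n,h_n)\big\}.
\end{align*}
Now let $\tau_n(y,v)=(0,\pi_n(y))$. Again (c) holds. Given $(y,v)\in G_n^*$ and $h\in V_n$, put $w=\pi_n(y+h)-h$. By \eqref{EqAdd} and Proposition \ref{PropSections},
\[\|w\|_2\leq3\|y\|_q+2\delta_n\|h\|_2,\]
and we have
\begin{align*}
(\Id+\tau_n)\big((y,v)+(h,0)\big)&=(y,v+w)+(h,h),\\
(\Id-\tau_n)\big((y,v)+(h,h)\big)&=(y,v-w)+(h,0).
\end{align*}
As $\sum_n\delta_n\leq1$, this gives (d) for the pair $(Z_I^*,Y_I^*)$ in place of $(Y,Z)$. So $X_I^*\simeq Z_I^*\oplus\ell_q$ is uniformly homeomorphic to $Y_I^*\oplus\ell_q\simeq\ell_q\oplus\ell_2$.
\end{proof}

\subsection{The linear structure}
Let $Q_I:X_I\to W_I$ be the operator which vanishes on the summand $\ell_p$ and sends $(x_n,v_n)_n\in Z_I$ to $(R_nx_n)_n$. It is onto, by Lemma \ref{LemLift} with $k=1$ and because $p>2$. On its kernel, the norm of $X_I$ agrees with that of $G_I\oplus\ell_p$. So $\ker Q_I$ is isomorphic to a subspace of $\ell_p$.

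The next proposition, together with Theorem \ref{ThmHomeo}, already answers the problem stated in Section \ref{SecIntro}.

\begin{proposition}\label{PropNotIso}
No space $X_I$ is isomorphic to $\ell_p\oplus\ell_2$.
\end{proposition}

\begin{proof}
Otherwise there is a projection $P$ on $X_I$ with range isomorphic to $\ell_2$ and kernel isomorphic to $\ell_p$. By (F2), $Q_IP$ is a compact perturbation of the surjection $Q_I$, so its range is closed and has finite codimension. Since $P(X_I)\simeq\ell_2$, the operator $Q_I$ has a bounded linear section over this range, and therefore it has a bounded linear section $u:W_I\to X_I$. For $n\in I$, the $E_n$-coordinate of the restriction of $u$ to $V_n$ is a linear section of $R_n$. By condition (3), $\|u\|\geq\Lambda_n$ for all $n\in I$, which is absurd.
\end{proof}

\begin{proposition}\label{PropDistinct}
If $I$, $I'$ and $I\setminus I'$ are infinite, then $X_I$ and $X_{I'}$ are not isomorphic.
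\end{proposition}

\begin{proof}
Suppose that $T:X_{I'}\to X_I$ is an isomorphism. For $n\in I$, let $T_n:X_{I'}\to E_n$ be its $E_n$-coordinate. Below, $C$ denotes constants independent of $n$. By Lemma \ref{LemLift}, $R_nT_n$ maps $CB_{X_{I'}}$ onto a set containing $B_{V_n}$.

By (F2), $Q_IT$ is compact on $\ker Q_{I'}$. So the norms of the restrictions of $R_nT_n$ to $\ker Q_{I'}$ tend to $0$. The space $X_{I'}$ embeds in $L_p$ and so has type $2$. By (F3), these restrictions extend to operators $K_n:X_{I'}\to V_n$ with $\|K_n\|\to0$. Then
\[R_nT_n-K_n=B_nQ_{I'}\]
for some $B_n:W_{I'}\to V_n$ with $\|B_n\|\leq C$. For large $n$, the operators $R_nT_n-K_n$ are still uniformly open, and hence so are the $B_n$. As $W_{I'}$ is a Hilbert space, $B_n$ has a right inverse $S_n$ with $\|S_n\|\leq C$.

Let $n\in I\setminus I'$ be large. Write $S_n=S_n^-+S_n^+$, where $S_n^-$ takes values in the blocks $V_l$ with $l<n$, and $S_n^+$ in those with $l>n$. For $l>n$ we have $\dim V_n\leq d_l$ and $4\eps_l^{1/p}\leq1/d_l$. Applying the second part of Lemma \ref{LemLift} in each of these blocks, we get $u:V_n\to X_{I'}$ with $Q_{I'}u=S_n^+$ and $\|u\|\leq C$. The operator $B_nS_n^-$ has rank less than $d_n$. So, by the first part of that lemma, it equals $R_nu'$ for some $u':V_n\to E_n$ with $\|u'\|\leq C\sqrt{d_n}$. Therefore
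\[R_n(T_nu+u')=K_nu+B_nS_n^++B_nS_n^-=\Id_{V_n}+K_nu.\]
For large $n$, $\|K_nu\|\leq1/2$. Then $(T_nu+u')(\Id+K_nu)^{-1}$ is a linear section of $R_n$ of norm at most $C\sqrt{d_n}$. This contradicts condition (3), because $\Lambda_n=nd_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmMain}]
Let $I$ range over a family of continuum many infinite subsets of $\N$ with pairwise finite intersections. By Theorem \ref{ThmHomeo} and Proposition \ref{PropDistinct}, the spaces $X_I$ prove the theorem for the exponent $p>2$. They are reflexive, so their duals are mutually nonisomorphic as well, and these prove it for the conjugate exponent $q<2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorSums}]
If no exponent equals $2$, this is \cite[Theorem 5.3]{KR}. Otherwise, the sum can be written as $E=\ell_s\oplus\ell_2\oplus F$ with $s\neq2$. If $X$ is uniformly homeomorphic to $\ell_s\oplus\ell_2$, then $X\oplus F$ is uniformly homeomorphic to $E$. So, if $E$ were determined by its uniform structure, Theorem \ref{ThmMain} would give continuum many mutually nonisomorphic complemented subspaces of $E$. But, by the theorem of Edelstein and Wojtaszczyk \cite{EW}, every infinite dimensional complemented subspace of $E$ is isomorphic to the sum of some of the spaces $\ell_{p_1},\ldots,\ell_{p_n}$.
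\end{proof}

\begin{remark}
The second question in \cite[Problem 1]{GLZ} concerns $L_p$, and our examples do not bear on it. Indeed, $X_I$ is complemented in $L_p$, so $X_I\oplus L_p\simeq L_p$.
\end{remark}

\end{document}
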